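# The type of a finite $H$–space without 2–torsion

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study connected mod 2 finite $H$–spaces whose 2–local homology is a torsion-free associative ring. We show that, in every rank, such a space has the rational cohomology of a product of circles, special unitary groups, symplectic groups and seven-spheres. For this we prove that the cohomology generators outside dimension 7 come from Chern classes of the projective plane, and we determine which of these Chern classes can vanish. The main tool is a mod 4 form of the Adem relations.

## 1 Introduction

Throughout the paper, spaces are localized at 2 and $\mathbb Z$ stands for $\mathbb Z_{(2)}$. An $H$–space $X$ is *mod 2 finite* if $H_*(X;\mathbb Z)$ is finitely generated. If $X$ is also connected, then $H^*(X;\mathbb Q)$ is an exterior algebra. The list of the degrees of its generators is the *type* of $X$, and their number is the *rank*.

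A classical problem asks whether a finite $H$–space without 2–torsion must have the type of a product of a Lie group and seven-spheres. In rank one this is the Hopf invariant one theorem of Adams [1], and Hubbuck [13] treated the ranks up to five. For loop spaces the answer is known by Lin–Williams [14] and by the classification of 2–compact groups [5]. In arbitrary rank and without a classifying space, Hemmi [10] and Lin–Williams [15] obtained results on spaces with no 3–dimensional generator, under additional vanishing hypotheses.

The basic general restriction is the theorem of Thomas [18] on the action of the Steenrod squares. Hemmi–Kawamoto [12, Theorem A] proved an odd primary counterpart for $A_p$–spaces with an $AC_n$–structure, $n>(p-1)/2$, and observed that at $p=2$ this hypothesis amounts to an $H$–structure. We return to the prime 2 and pass from such restrictions to a classification of the types. We assume the following condition:

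**(H)** $H_*(X;\mathbb Z)$ is torsion-free, and its Pontryagin product is associative.

Associativity of the homology is a customary hypothesis in this subject (cf. [10], [15], [18]). It holds for homotopy associative $H$–spaces and for $S^7$.

Let $P_2(X)\supset\Sigma X$ be the projective plane of $X$. By evaluating the Chern class $c_m$ on the suspension of a class in $H_{2m-1}(X;\mathbb Z/2)$, we get a homomorphism $\widetilde K(P_2(X))\to\mathbb Z/2$. Let $W_m$ be the vector space of these homomorphisms.

**Theorem A.** *If $X$ is a simply connected mod 2 finite $H$–space satisfying* (H), *then the following hold:*

(1) *For $m\ne4$, the suspension of any primitive class in $H^{2m-1}(X;\mathbb Z/2)$ is the restriction of $c_m(\xi)$ for some $\xi\in\widetilde K(P_2(X))$.*

(2) *For $j\ge1$,*
$$W_{2j+2}\subset W_{2j}\qquad\text{and}\qquad W_{2j+2}\cap W_3\subset W_{2j+1}\subset W_{2j}\cap W_3 .$$

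The exception $m=4$ is necessary, as $S^7$ shows. From Theorem A we obtain our main result:

**Theorem B.** *Any connected mod 2 finite $H$–space satisfying* (H) *has the type of a product*
$$(S^1)^r\times SU(n_1)\times\cdots\times SU(n_p)\times Sp(k_1)\times\cdots\times Sp(k_q)\times(S^7)^s .$$

Every such product satisfies (H), so this is the complete list of types. The absence of torsion is essential, since no exceptional Lie group has a type on the list.

If the exception in Theorem A (1) does not occur, then we also get the Steenrod operations.

**Theorem C.** *Let $X$ be as in Theorem A, and assume that the conclusion of* (1) *holds for $m=4$. Then $H^*(X;\mathbb Z/2)$ is isomorphic, as a Hopf algebra over the Steenrod algebra, to the cohomology of a product of special unitary and symplectic groups.*

We do not determine the homotopy type of $X$, and we do not know how to remove the associativity in (H).

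The paper is arranged as follows. In Section 2 we construct from $P_2(X)$ an algebra $A$ concentrated in degrees divisible by 4. The Steenrod operations on $A$ are defined mod 4, and we prove Adem relations for them (Theorem 2.6). In Section 3 we show that $A$ is generated by halves of characteristic classes (Proposition 3.3). We then show that a generator of degree at least 12 which is not a characteristic class forces another one in the next degree (Proposition 3.4), against finiteness. In Section 4 we treat the remaining degrees and prove the theorems.

## 2 Projective planes

Until the proof of Theorem B, we assume that $X$ is as in Theorem A, and we put $Y=P_2(X)$. Cohomology has coefficients in $\mathbb Z$, and congruences are mod 2 unless another modulus is shown.

By the Samelson–Leray theorem over $\mathbb Q$ and over $\mathbb Z/2$, the algebra $H^*(X)$ is exterior on primitive generators of odd degree, and the reduced coproduct has torsion-free cokernel. Let $N\subset \widetilde H^*(Y)$ be spanned by the images, under $Y\to\Sigma X\wedge\Sigma X$, of the tensors with a decomposable factor. The cofibration defining $Y$ gives the following result.

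**Theorem 2.1** (Browder–Thomas [7]; see also [13]). *$H^*(Y)$ is torsion-free, and $N$ is an ideal containing all classes of odd degree. The quotient $B=\widetilde H^*(Y)/N$ is the augmentation ideal of a polynomial algebra over $\mathbb Z$ truncated at height 3. Its generators restrict to the suspensions of the primitive generators of $H^*(X)$.*

We write $B^m$ for the part of degree $2m$, and $QB$ for the indecomposable module. Let $h(m)$ be the largest power of 2 dividing $m$.

**Theorem 2.2** (Thomas [18]; see [11, (1.1)] for this form). *Let $h=h(m)$. Then $Sq^{2h}$ vanishes on $QB^m/2$. If $m\ne h$, then $Sq^{2h}\colon QB^{m-h}/2\to QB^m/2$ is onto.*

Following Adams–Atiyah [4] and Hubbuck [13], we use the $K$–theory of $Y$. If $\xi\in \widetilde K(Y)$ has filtration $2m$ and $ch_m\xi=y$, then by Adams [2] and Atiyah [6],
$$2^k ch_{m+k}\,\xi\ \text{ is integral and reduces mod 2 to }\ \chi(Sq^{2k})y. \tag{2.1}$$

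Let $I\subset\widetilde H^*(Y)$ be a graded ideal which contains all classes of odd degree and has torsion-free quotient. We call $I$ *liftable* if each class of even degree in $I$ is the leading term of some $ch\,\xi$ lying in $I\otimes\mathbb Q$.

In this case the image of $ch\,\widetilde K(Y)$ in $(\widetilde H^*(Y)/I)\otimes\mathbb Q$ is a lattice closed under products and Adams operations. An element of it with no components below degree $2m$ comes from filtration $2m$, and so its leading term is integral. By (2.1), $I/2$ is closed under the Steenrod algebra. The ideal $N$ is liftable, as one sees by lifting each factor to $K^*(X)$.

**Lemma 2.3.** *Let $J\subset B$ be the ideal generated by the $B^m$ with $m$ odd. Then its preimage in $\widetilde H^*(Y)$ is liftable.*

*Proof.* By Theorem 2.2, there are classes $y_i$ of degrees divisible by 4 such that the $Sq^2y_i$ form a basis of $\bigoplus_{m\text{ odd}}QB^m/2$. Lift $y_i$ to $\xi_i$, and put $\zeta_i=ch(\xi_i-\psi^{-1}\xi_i)\in B\otimes\mathbb Q$. Then $\zeta_i$ has components only for odd $m$, and its leading term reduces to $Sq^2y_i$ by (2.1). These leading terms generate $J$, which proves the lemma. ∎

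Put $A=B/J$. It is again truncated polynomial at height 3. Let $A^n$ be its part of degree $4n$, and call $n$ the *weight*. Then $QA^n=QB^{2n}$.

Let $E\subset A\otimes\mathbb Q$ be the image of $ch\,\widetilde K(Y)$. We write $x_n$ for the component of $x$ in weight $n$, and $F^mE$ for the elements with no components below weight $m$. For $x\in F^mE$ we call $x_m$ the leading term, even if it is zero.

By lifting generators we get a ring isomorphism $\sigma\colon A\to E$ such that $\sigma(y)$ has leading term $y$. Define
$$S_ky=4^k\sigma(y)_{m+k}\qquad\text{for }y\in A^m.$$
By (2.1), $S=\sum S_k$ is a ring automorphism of $A$. If $x=\sigma(y+y'+\cdots)$ with $y\in A^m$, $y'\in A^{m+1},\dots$, then
$$4^kx_{m+k}=S_ky+4S_{k-1}y'+16(\cdots). \tag{2.2}$$
Thus $S_k$ mod 4 is independent of $\sigma$. We put
$$R=\textstyle\sum R_k=S^{-1},\qquad d=S_1,\qquad L=S_2-\tfrac12S_1^2=\tfrac12R_1^2-R_2 .$$
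Then $R_k\equiv Sq^{4k}$, and so mod 2 the $R_k$ satisfy the same Adem relations as the $Sq^k$. The operators $d$ and $L$ are components of $\log S$, and hence are derivations.

A *functional* on $A^n$ is a homomorphism $c\colon A^n\to\mathbb Z$. Operators act on functionals from the right, by composition. The *quadratic part* of $c$ is the symmetric form $|c|(y,y')=c(yy')$ on $QA$, and every symmetric form of weight $n$ is a quadratic part. Let $Q_n$ be the module of functionals on $A^n$ with $|c|=0$. For such functionals we write $u\cdot v=u\otimes v+v\otimes u$.

By Theorem 2.2, no generator $Sq^{2^i}$ of the Steenrod algebra increases $h(m)$ on $QB/2$. Thus, for $v\in Q_n$ and $h=h(n)$,
$$vS_k\equiv vR_k\equiv0\quad\text{if }h\nmid k, \tag{2.3}$$
$$vR_h\equiv 0\ \text{ implies }\ v\equiv0\quad\text{if }n\ne h. \tag{2.4}$$
Since $d^2\equiv0$, we also have, for odd $j\ge3$:
$$\text{each element of }dA^j\text{ is congruent to }dz\text{ with }z\text{ decomposable.} \tag{2.5}$$

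The next lemma is of the same kind as the results of [18].

**Lemma 2.4.** *If $n\equiv1\bmod4$ and $n>1$, then $R_2\colon QA^{n-2}/2\to QA^n/2$ is onto. Also $Sq^4\colon QB^3/2\to QB^5/2$ is onto.*

*Proof.* Let $v\in Q_n$ with $vR_2\equiv0$, and choose $c$ with $|c|=v\otimes v$. Then $|cR_2|\equiv vd\otimes vd$, and so $|cR_2d|\equiv0$. For $y\in dA^{n-1}$ the Adem relations give $y^2\equiv R_2dR_{n-3}y$. By (2.5), $v(y)^2=c(y^2)\equiv0$. Hence $v\equiv0$ by (2.4). The same argument in $B$, with $Sq^{2k}$ in place of $R_k$, gives the second statement. ∎

For $y\in A^m$, the component of $\sigma^{-1}\psi^k\sigma(y)$ in weight $m+j$ is
$$4^{-j}\sum_{i=0}^j k^{2(m+i)}R_{j-i}S_iy. \tag{2.6}$$

**Lemma 2.5.** *The operator $L$ preserves $A$. Moreover, for $y\in A^m$ we have the following:*

(1) *$R_my\equiv y^2$, and $R_jy\equiv0\bmod4$ for $j>m$.*

(2) *If $x\in F^mE$ has leading term $y$, then $\psi^3x-x$ is congruent mod $2E$ to an element of $F^{m+2}E$ with leading term $Ly$.*

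*Proof.* For $k=2$, the element (2.6) is $4^{m-j}(R_jy+4(\cdots))$. It is integral, and $\psi^2x\equiv x^2$. This gives (1). For $k=3$ and $j=1,2$, it is $2\cdot9^m\,dy$ and $9^m(4S_2+L)y$, respectively. This gives the other statements. ∎

Now we prove the mod 4 Adem relations. Mod 2, the statement is a variant of the generating function form of Bullett–Macdonald [8].

**Theorem 2.6.** *For $y\in A^m$ there are $y_{ij},y'_{ij}\in A$ with*
$$\sum_{a,b}s^at^b\,R_bR_ay\equiv\sum_{i,j}(y_{ij}+2st\,y'_{ij})(s+t)^i(st^2)^j \mod 4 .$$

*Proof.* We use Brown–Peterson cohomology (see [3, Part II]). Let $\Lambda=H_*(BP)=\mathbb Z[\ell_1,\ell_2,\dots]$, where $\log x=\sum\ell_ix^{2^i}$ and $\ell_0=1$. The Hazewinkel generators of $BP_*\subset\Lambda$ have degrees $\equiv2\bmod4$ and satisfy $v_i\equiv2\ell_i\bmod4\Lambda$.

The Boardman map embeds $BP^*(Y)$ in $H^*(Y)\otimes\Lambda$. The total Quillen operation $r_\tau=\sum r_I\tau^I$ acts through the factor $\Lambda$, by $\ell_n\mapsto\sum\ell_i\tau_{n-i}^{2^i}$. In particular, each $\partial/\partial\ell_i$ is one of the $r_I$.

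The substitution $\mathrm{Td}\colon\ell_i\mapsto2^{-i}$ is the Chern character of the Conner–Floyd map $BP\to K$. The Hattori–Stong theorem [9], [17] says that $\alpha\in\Lambda\otimes\mathbb Q$ lies in $BP_*$ if $\mathrm{Td}(r_\tau\alpha)\in\mathbb Z[\tau]$.

*Step 1: the image $M\subset A\otimes\Lambda$ of $\widetilde{BP}{}^*(Y)$ is free over $BP_*$ on lifts of a basis of $A$.*

It suffices to show that each class in the kernel of $\widetilde H^e(Y)\to A$ has a lift with zero image in $M$. We use downward induction on $e$. By the inductive hypothesis, the image $M'$ of the elements of filtration $>e$ is free on lifts of a basis of $A$ in degrees $>e$.

Let $\eta\in M$ be the image of any lift of our class. Then $\eta\in M'\otimes\mathbb Q$, and we must show that $\eta\in M'$. If not, then after subtracting an element of $M'$, we may assume that the component of $\eta$ of lowest weight has a coefficient $\alpha\notin BP_*$. But $\mathrm{Td}(r_\tau\eta)\in E[\tau]$, and elements of $E$ have integral leading terms by Lemma 2.3. Thus $\mathrm{Td}(r_\tau\alpha)\in\mathbb Z[\tau]$, which contradicts the Hattori–Stong theorem.

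*Step 2: a total operation.*

Since $BP_{4k}\subset4\Lambda$ for $k>0$, a homogeneous lift of $y$ to $M$ is unique mod $4(A\otimes\Lambda)$. This defines a ring homomorphism $\Phi\colon A\to A\otimes\Lambda/4$. Since $\partial/\partial\ell_i$ preserves $M$ and has degree $\equiv2\bmod 4$, Step 1 gives
$$\partial\Phi(y)/\partial\ell_i=2\sum_j\ell_j\,\Phi(z_{ij})\qquad\text{for some }z_{ij}\in A.$$
It follows first that, for every $y$, the reduction of $\Phi(y)$ mod 2 is a polynomial in the $\ell_i^2$. Applying this to the $z_{ij}$, we see that $\Phi(y)\in A\otimes\Lambda_0$, where $\Lambda_0\subset\Lambda/4$ is the subring generated by the $\ell_i^2$ and the $2\ell_i\ell_j$.

The coefficient of $\ell^I$ in $\Phi(y)$ is lifted by applying $r_I$ to a lift of $y$. Hence
$$(\Phi\otimes1)\Phi=(1\otimes\Delta)\Phi, \tag{2.7}$$
where the linear map $\Delta\colon\Lambda\to\Lambda\otimes\Lambda$ is obtained from $r_\tau$ by keeping the terms whose degree in $\tau$ is divisible by 4 and writing $1\otimes\ell_i$ for $\tau_i$. The same construction, with the same $\Delta$, applies to the cohomology of a product of quaternionic projective spaces.

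*Step 3: comparison with $\mathbb HP^\infty$.*

Let $w=z^2\in H^4(\mathbb HP^\infty)\subset H^4(\mathbb CP^\infty)$, and put $F=F(w)=\Phi(w)$. Then $F=-e\bar e$, where $\log e=z=-\log\bar e$. Put $\Gamma=\sum_{i\ge1}\ell_iF^{2^{i-1}}$. From $\log e+\log\bar e=0$ we get $e+\bar e\equiv0\bmod 2$, and then
$$e^{2k}+\bar e^{2k}\equiv2F^k,\qquad e^{2k+1}+\bar e^{2k+1}\equiv2\Gamma F^k \mod 4.$$
Expanding $w=-\log e\,\log\bar e$, we find
$$w\equiv F+\Gamma^2 \mod 4. \tag{2.8}$$
Thus the coefficients of $F(w)$ generate $\Lambda_0$. We can therefore write $\Phi(y)=\sum_\mu y_\mu\,\mu(F)$ with $y_\mu\in A$, where $\mu$ runs over the monomials in the coefficients of a power series $w+\cdots$.

Each $\mu(F)$ is a coefficient of $\Phi(w_1\cdots w_r)$ on a product of quaternionic projective spaces. So the iterates of $\Delta$ on $\mu(F)$ can be computed on these products, and (2.7) gives the following principle:

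*If a composite of specializations of $\Phi$ sends $w$ to $G(w)$, then it sends $y$ to $\sum y_\mu\,\mu(G)$.*

By (2.2), the specialization $\ell_i\mapsto2^{-i}(2\sqrt t)^{2^i-1}$ of $\Phi$ is $S(t)=\sum t^kS_k$ mod 4. By (2.8), its inverse $R(t)$ sends $w$ to $w+tw^2$. In a bounded range of degrees $S(t)$ mod 4 is unipotent, and hence of finite order. So $R(t)$ is a positive power of $S(t)$, and the principle applies to $R(t)R(s)$. Here
$$G(w)=w+(s+t)w^2+2st\,w^3+st^2w^4 .$$
This completes the proof. ∎

Part (2) of the next corollary is the form of Adams's theorem [1] that we need. The idea of deriving that theorem from cobordism goes back to Novikov [16].

**Corollary 2.7.** (1) *If $y\in A^m$ and $0\le j\le m$, then $R_{2j}R_my\equiv R_{m+j}R_jy\bmod4$.*

(2) *Let $h\ge4$ be a power of 2. If a functional $c$ satisfies $cS_k\equiv0\bmod4$ for $0<k<h$, then $cR_h\equiv0$.*

*Proof.* Put $\alpha=s+t$, $\beta=st^2$ and $\delta=st$.

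(1) By Lemma 2.5, the left side in Theorem 2.6 has degree at most $m$ in $s$. The terms of highest degree in $s$ of $\alpha^i\beta^j$ and $\delta\alpha^i\beta^j$ are $s^{i+j}t^{2j}$ and $s^{i+j+1}t^{2j+1}$, and these are all distinct. Thus, mod 4, we have $y_{ij}=0$ for $i+j>m$ and $2y'_{ij}=0$ for $i+j\ge m$. Then the coefficients of $s^mt^{2j}$ and of $s^jt^{m+j}$ on the right side are both $y_{m-j,j}$.

(2) We have $cR_k\equiv0\bmod4$ for $0<k<h$. Suppose that $c(R_hy)$ is odd. Applying $c$ to Theorem 2.6, we get
$$s^h+t^h\equiv g_0(\alpha,\beta)+2\delta g_1(\alpha,\beta)\mod 4$$
for some polynomials $g_0$ and $g_1$. Now $s^h+t^h\equiv\alpha^h+2\delta^{h/2}\bmod4$, and $\alpha,\beta$ are algebraically independent mod 2. So $\delta^{h/2}=\beta^{h/4}s^{h/4}$ lies in
$$C=\mathbb F_2[\alpha,\beta]+\delta\,\mathbb F_2[\alpha,\beta].$$

If $\beta$ divides $g_0+\delta g_1\in C$ in $\mathbb F_2[s,t]$, then by setting $t=0$ we see that it divides $g_0$, and then $g_1$, in $\mathbb F_2[\alpha,\beta]$. Hence $s^{h/4}\in C$. But every element of $C$ has the same value at $(1,0)$ and at $(0,1)$, which is a contradiction. ∎

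## 3 Characteristic classes

First we prove the following consequence of the mod 4 relations.

**Proposition 3.1.** *If $n$ is even and $v\in Q_n$, then $vL\equiv0$.*

*Proof.* Let $y\in A^m$ with $m=n-2\ge2$, and write $R_my=y^2+2z$. By Lemma 2.5 and three applications of Corollary 2.7 (1),
$$2(Ly)^2\equiv R_{m+2}(2R_2-R_1^2)y\equiv(2R_4-R_2^2)(y^2+2z)\mod 4.$$
By the Cartan formula, $(2R_4-R_2^2)(y^2)$ is congruent mod 4 to twice an element of $yA+(dy)A$, because the two terms $2(R_2y)^2$ cancel. Moreover, $R_2^2z\equiv dR_2dz$, and by (2.5) this is congruent to $dz'$ with $z'$ decomposable. Thus
$$(Ly)^2\in dz'+yA+(dy)A+2A .$$
A functional with quadratic part $v\otimes v$ is even on the right side, since $vd\equiv0$ by (2.3). Hence $v(Ly)\equiv0$. ∎

Let $U=e^z-2+e^{-z}$ and $f(w)=\sinh^2\sqrt w\in\mathbb Z[[w]]$, so that $U=4f(z^2/4)$. On $\mathbb HP^\infty$ we can take $\sigma(w)=U$. Then $Sw=f(w)$, and so $f^{-1}(w)\equiv w+w^2\bmod4$ by the proof of Theorem 2.6.

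We write $[w^n]$ for the coefficient of $w^n$. For $0\le k<n$, put
$$\gamma(n,k)=\frac n{n-k}\,[w^n]f^{n-k}=[w^k]\bigl(f^{-1}(w)/w\bigr)^{-n},$$
where the second equality is Lagrange inversion. Then $\gamma(n,k)\equiv\binom{-n}k\bmod4h(n)$. In particular,
$$\gamma(n,k)\text{ is an odd multiple of }h(n)/h(k)\quad\text{for }0<k\le h(n). \tag{3.1}$$

Let $\mathscr X=2E+F^2E$. For $x\in\mathscr X$ we define elements of $A\otimes\mathbb Q$ by
$$q_j=\tfrac12(2j-1)!\,x_j,\qquad \bar q_j=\begin{cases}q_j&\text{for $j$ odd,}\\ q_j-\frac12q_{j/2}^2&\text{for $j$ even.}\end{cases}$$
If $x=2\,ch\,\xi$, then $q_j=-c_{2j}(\xi)$ modulo decomposables. The other elements of $\mathscr X$ give halves of characteristic classes, such as the generator belonging to $S^7$.

Write $x\equiv x'\bmod 2E$ with $x'\in F^2E$, taking $x'=0$ if $x\in2E$. Put $a_{2i}=L^{i-1}x'_2$, and $a_j=0$ for odd $j$. By Proposition 3.1, $a_j$ is decomposable mod 2 for $j\ge3$. It follows that
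$$c(a_j)\equiv0\quad\text{if }j\ge6\text{ and }|cL|\equiv0. \tag{3.2}$$

**Lemma 3.2.** *For $x\in\mathscr X$ we have $\bar q_j\in A$ for all $j$, and*
$$S_kq_{n-k}\equiv\gamma(n,k)\,q_n+2S_{k-1}a_{n-k+1}\mod 4A\qquad(0<k<n). \tag{3.3}$$
*Moreover, the following hold mod $2A$:*
$$Lq_j\equiv q_{j+2}+da_{j+1}\qquad\text{for $j$ odd}, \tag{3.4}$$
$$L\bar q_{2m}\equiv a_{2m+2}+\begin{cases}q_{m+1}^2&\text{for $m\ge2$ even,}\\ q_mq_{m+2}&\text{for $m\ge3$ odd.}\end{cases} \tag{3.5}$$

*Proof.* The $\psi^kU$ with $k\ge1$ form a basis of $U\mathbb Z[U]$. Let $\rho_j$ be the integral combination of the $\psi^k$ with $\rho_jU=U^j$, and put $\lambda_j=\rho_j/j$. Then $\rho_j$ acts in weight $n$ as multiplication by $\frac12(2n)!\,[z^{2n}]U^j$, and so
$$\tfrac12\lambda_jx=\sum_{k\ge0}4^{-k}\gamma(j+k,k)\,q_{j+k}. \tag{3.6}$$

First let $j$ be odd. Since $\psi^3U=U(3+U)^2$, the operator $(\psi^3-1)\rho_j$ is congruent to $\rho_{j+2}$ plus a combination of the $\rho_i$ with $i\ge j+4$. By Lemma 2.5 (2) and induction on $j$,
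$$\lambda_jx=2p+r\qquad\text{with }p\in F^jE,\ r\in F^{j+1}E,\ r_{j+1}\equiv a_{j+1}.$$
Thus $q_j\in A$, and (2.2) and (3.6) give (3.3) for $n-k=j$.

Next we consider even indices. Let $A'$ be spanned by $A$ and the elements $y^2/2$ with $y\in A$, and put $E'=\sigma(A')$. Then $2A'\subset A$, the modules $A'$ and $A$ agree in odd weights, and $S$ preserves $A'$. The operator $\theta=\psi^2/2$ preserves $E'$, and $\theta F^mE'\subset2E'+F^{2m}E'$ by (2.6).

From $\psi^2U=U(4+U)$ we get
$$\theta\lambda_j=\lambda_{2j}+\sum_{i=1}^j4^i\Bigl(\tbinom ji-\tfrac12\tbinom{j-1}{i-1}\Bigr)\lambda_{2j-i},$$
where the coefficients in the sum are even. By induction, for even $j$ we have $\lambda_jx=2p+r$ with $p\in F^jE'$ and $r\in F^{j+2}E'$. Thus $q_j\in A'$. By (2.2) and (3.6), the difference $S_kq_j-\gamma(j+k,k)q_{j+k}$ lies in $4A+8A'=4A$. This proves (3.3).

The numbers $\gamma$ form the matrix of the substitution $w\mapsto f(w)$ on the forms $w^{j-1}dw$, and the inverse matrix belongs to $f^{-1}$. Inverting (3.3) mod $2A$, we get
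$$R_mq_m\equiv2\,[w^{2m}](f^{-1})^m\cdot q_{2m}\equiv2q_{2m}\mod 2A.$$
On the other hand, $R_my\equiv y^2\bmod2A$ for all $y\in A'$ of weight $m$, by Lemma 2.5 (1) and the Cartan formula. Hence $\bar q_{2m}\in A$.

Finally, $\gamma(n,2)-\frac12\gamma(n-1,1)\gamma(n,1)$ is an odd multiple of $n$. So (3.3) gives
$$Lq_{n-2}\equiv nq_n+a_n+da_{n-1}\mod 2A .$$
This is (3.4) for odd $n$. For $n=2m+2$ it gives (3.5), because $nq_n\equiv(m+1)q_{m+1}^2$ and $L(q_m^2/2)=q_mLq_m$. ∎

For $v\in Q_n$, formula (3.3) gives
$$(vS_k)(q_{n-k})\equiv\gamma(n,k)\,v(q_n)\mod 4\qquad\text{if }n-k\ge2\text{ or }x\in2E. \tag{3.7}$$

**Proposition 3.3.** *For every $n$, the classes $\bar q_n$ with $x\in\mathscr X$ span $QA^n$. For $n=1$, those with $x\in2E$ suffice.*

*Proof.* This is clear for $n\le2$. Let $n\ge3$, and let $v\in Q_n$ be even on all the $q_n$. We show that $v\equiv0$.

First we treat, by induction, the $n$ which are not powers of 2. If $n\equiv3\bmod4$, then the result is known in weight $n-1$, so $vd\equiv0$ by (3.7), and $v\equiv 0$ by (2.4). If $n\equiv1\bmod4$, we use weight $n-2$ and Lemma 2.4 in the same way.

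If $n$ is even, put $h=h(n)$. There is no power of 2 strictly between $n-h$ and $n$. So (3.1) and (3.7) give $vS_k\equiv0\bmod4$ for $0<k<h$. Then $vR_h\equiv0$, by Corollary 2.7 (2) if $h\ge4$, and by Proposition 3.1 and $R_2=\frac12d^2-L$ if $h=2$. Hence $v\equiv0$ by (2.4).

Next we treat the powers $n\ge4$ of 2, again by induction. As above, $vS_k\equiv0\bmod4$ for all $k>0$. Choose $c$ on $A^{2n}$ with $|c|=v\otimes v$, and let $0<k<n$. Then $|cS_k|\equiv0\bmod4$. Moreover, $c(S_k\bar q_{2n-k})\equiv0\bmod4$ by (3.3), for the following reasons:

- $4$ divides $\gamma(2n,k)$, and $c(q_{2n})=c(\bar q_{2n})+\frac12v(q_n)^2$ is an integer.
- $c(S_{k-1}a_{2n-k+1})$ is even. For $k>1$ this holds because $a_{2n-k+1}$ is decomposable mod 2, and for $k=1$ it follows from (3.2) and Proposition 3.1.
- For even $k$, the square in $\bar q_{2n-k}$ contributes $\frac12v(S_{k/2}q_{n-k/2})^2\equiv0\bmod 8$.

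The result is known in weight $2n-k$, and so $cS_k\equiv0\bmod4$. By Corollary 2.7 (2), $v(y)^2\equiv c(R_ny)\equiv0$ for all $y\in A^n$. ∎

By Proposition 3.3, (3.1) and (3.7), every $v\in Q_n$ satisfies
$$vS_k\equiv0\mod4\qquad\text{for }0<k<h(n)/2. \tag{3.8}$$

For a functional $c$ on $A^n$, let $[c]\colon\mathscr X\to\mathbb Z/2$ be the function $x\mapsto c(\bar q_n)$, and let $\langle c\rangle$ be its restriction to $2E$. For $v\in Q_n$, Proposition 3.3 says that $[v]=0$ implies $v\equiv0$. If $n=1$, then $\langle v\rangle=0$ is enough.

**Proposition 3.4.** *Let $v\in Q_n$ with $n\ge3$. Let $b<n$ be a positive odd integer, with $b=1$ if $n$ is even. Then there are $u\in Q_b$ and a functional $c$ on $A^{n+b}$ with*
$$|c|\equiv u\cdot v\qquad\text{and}\qquad\langle c\rangle=\langle u\rangle=\langle v\rangle .$$
*Moreover, if $u\equiv0$, then $[c]=[v]$.*

*Proof.* First assume that $n$ is odd. For odd $i\le n$, put $v_i=vL^{(n-i)/2}\in Q_i$. By (3.4), $[v_i]=[v]$ for $i\ge3$, and $\langle v_1\rangle=\langle v\rangle$. Put $u=v_b$ and $2m=n+b$. Choose $c'$ on $A^{2m+2}$ with
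$$|c'|=v_{b+2}\otimes v_n+v_{b+4}\otimes v_{n-2}+\cdots+v_n\otimes v_{b+2},$$
and put $c=c'L$. The inner terms of $|c|$ cancel in pairs, and so $|c|\equiv u\cdot v$. By (3.5),
$$c(\bar q_{2m})\equiv v(q_n)+c(a_{2m}).$$
The last term is even if $x\in2E$. It is also even if $u\equiv0$, since $a_{2m}$ is decomposable mod 2. This settles the odd case.

Now assume that $n$ is even, and put $h=h(n)$. We construct, for
$$i=n-\tfrac h2,\ \ n-\tfrac{3h}4,\ \dots,\ n-h+1,\qquad\text{and then}\qquad i=n-h-1,\ n-h-3,\ \dots,\ 1,$$
a pair $(u,c)$, with $u\in Q_i$ and $c$ a functional on $A^{n+i}$, such that
$$|c|=u\cdot v,\qquad[c]=[v],\qquad\langle u\rangle=\langle v\rangle .$$
It is enough to obtain the first equation mod 2, since we may add twice a functional to $c$. The third equation will follow at each step from (3.1) and (3.7), or from (3.4).

*The first step.* Choose $c_0$ on $A^{2n}$ with $|c_0|=v\otimes v$, and put $k=h/2$. By (2.3), $u=\frac12vS_k$ is integral and $|c_0S_k|\equiv2u\cdot v\bmod4$.

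We compute $c_0(S_k\bar q_{2n-k})$ mod 4 by (3.3). The square in $\bar q_{2n-k}$ contributes nothing by (3.8). The term $2c_0(a_{2n})$, which occurs if $k=1$, vanishes by (3.2) and Proposition 3.1. Since $\gamma(2n,k)\equiv4\bmod8$ and $c_0(q_{2n})\in\frac12v(q_n)^2+\mathbb Z$, we get
$$c_0(S_k\bar q_{2n-k})\equiv2v(q_n)\mod4 .$$
By Proposition 3.3, $c=\frac12c_0S_k$ is integral, and $(u,c)$ is as required.

*The step from an even $i$.* Here $i=n-h+2k$, where $k\le h/4$ is a power of 2. Put $j=n+i$, so that $h(i)=h(j)=2k$. By (2.3), $u'=\frac12uS_k$ is integral, and by (3.8), $|cS_k|\equiv2u'\cdot v\bmod4$.

Since $i+k<n$, the functionals $c$ and $cS_k$ vanish on squares. Also $\gamma(j,k)\equiv2\bmod4$, and $c(a_j)$ is even by (3.2) and Proposition 3.1. So (3.3) gives
$$c(S_k\bar q_{j-k})\equiv2c(\bar q_j)\mod4.$$
Thus $(u',\frac12cS_k)$ is a pair for $i-k$.

*The step from an odd $i\ge3$.* We take $(uL,cL)$. Since $vL\equiv0$, we have $|cL|\equiv uL\cdot v$. By (3.4), with $j=n+i$,
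$$c(Lq_{j-2})\equiv c(q_j)+(cd)(a_{j-1}).$$
Now $|cd|\equiv ud\cdot v$, and both factors have even weight. So the last term is even by (3.2) and Proposition 3.1. This completes the proof. ∎

**Theorem 3.5.** (1) *If $n\ne2$ and $v\in Q_n$ satisfies $\langle v\rangle=0$, then $v\equiv0$.*

(2) *If $n\ge2$ and $v\in Q_n$, then $\langle v\rangle=\langle v'\rangle$ for some $v'\in Q_{n-1}$.*

*Proof.* (1) We may assume that $n\ge3$. Suppose that $\langle v\rangle=0$ and $v\not\equiv0$, so that $[v]\ne0$. Apply Proposition 3.4 with $b=1$. Since $u\in Q_1$ and $\langle u\rangle=0$, we have $u\equiv0$. Thus $c$ is congruent to some $v^+\in Q_{n+1}$ with $[v^+]=[v]$. Then $\langle v^+\rangle=0$ and $v^+\not\equiv0$. By repeating this we get generators of $A$ in all weights above $n$, which contradicts the finiteness of $X$.

(2) By (3.7), we can take $v'=vd$ if $n$ is odd, and $v'=\frac12vd$ if $n\equiv2\bmod4$. If $n\equiv0\bmod4$, take $c$ from Proposition 3.4. Then $|cS_2|\equiv u\cdot vS_2\equiv0$ by (2.3), so $cS_2$ is congruent to some $v'\in Q_{n-1}$. Since $\gamma(n+1,2)$ is odd, (3.3) gives $\langle v'\rangle=\langle c\rangle=\langle v\rangle$. ∎

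## 4 Proofs of Theorems A, B and C

For $\xi\in\widetilde K(Y)$, Newton's formula in $B\otimes\mathbb Q$ reads
$$s_m:=(m-1)!\,ch_m\xi=(-1)^{m-1}\Bigl(c_m-\tfrac12\sum_{0<i<m}c_ic_{m-i}\Bigr).$$
Thus $W_m$ consists of the maps $\xi\mapsto v(s_m)\bmod2$, where $v$ is a functional on $QB^m$. We say that $v$ *represents* this element of $W_m$. For $m=2n$ the element is $\langle v\rangle$, evaluated at $x=2\,ch\,\xi$. Hence Theorem 3.5 gives Theorem A (1) for even $m$, and the inclusions $W_{2j+2}\subset W_{2j}$.

Modulo decomposables, the Wu formula is
$$Sq^{2k}c_m\equiv\tbinom{m-1}kc_{m+k}. \tag{4.1}$$
It gives $W_{2j+1}\subset W_{2j}$. It also gives Theorem A (1) for odd $m$, by Theorem 2.2 if $m\ne5$ and by Lemma 2.4 if $m=5$.

For the remaining inclusions, put $O^r=B^{2r+1}$ and $o_r=s_{2r+1}\in O^r$. Then $O=\bigoplus_{r\ge1}O^r$ is an $A$–module, generated by the classes $o_r$.

**Lemma 4.1.** *There are operators $S_k\colon O^r\to O^{r+k}$ such that $S=\sum S_k$ satisfies $S(ay)=S(a)S(y)$ for $a\in A$ and $y\in O$, and*
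$$S_ko_r\equiv[w^{r+k}]f^r\cdot o_{r+k}\mod4 .$$

*Proof.* In the image of $ch\,\widetilde K(Y)$ in $B\otimes\mathbb Q$, let $\mathscr J$ be the ideal generated by the elements $\zeta_i$ of Lemma 2.3. It consists of all elements of this image which lie in $J\otimes\mathbb Q$. Let $\Omega$ be the projection of $\mathscr J$ to $O\otimes\mathbb Q$.

Extend $\sigma$ multiplicatively to an isomorphism $O\to\Omega$ by sending the leading term of $\zeta_i$ to $\zeta_i$, and define $S_k$ as in Section 2. These operators are integral by (2.1), and (2.2) holds for them.

For $x\in\mathscr J$ we have $\psi^2x-x^2\in2\mathscr J$, and $x^2$ projects to zero. So each $\psi^k/k$ preserves $\Omega$, and it acts on $O^n\otimes\mathbb Q$ as $k^{2n}$. Replace $\psi^k$ by $\psi^k/k$ in $\rho_r$, and apply the result to $ch(\xi-\psi^{-1}\xi)\in\Omega$. We obtain
$$\sum_{k\ge 0}4^{-k}\,[w^{r+k}]f^r\cdot o_{r+k}\in\Omega .$$
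Now the formula follows from (2.2). ∎

Thus the $o_r$ behave mod 4 like the classes $w^r$ on $\mathbb HP^\infty$. In particular, $L=S_2-\frac12S_1^2$ is integral on $O$, and we have
$$do_r\equiv r\,o_{r+1},\qquad Lo_r\equiv r\,o_{r+2},\qquad S_{h(r)}o_r\equiv o_{r+h(r)} .$$
For even $r$ we also have $S_{h(r)/2}\,o_r\equiv2o_{r+h(r)/2}\bmod4$. By composing functionals with $d$, $L$ and $\frac12S_{h(r)/2}$, we get
$$W_{2r+3},\,W_{2r+5}\subset W_{2r+1}\ \text{ for $r$ odd},\qquad W_{2r+h(r)+1}\subset W_{2r+1}\ \text{ for $r$ even}. \tag{4.2}$$
Hence $W_{2r+1}\subset W_3$ for all $r\ge1$. We put $V_j=W_{2j}\cap W_3$, so that $V_{j+1}\subset V_j$.

**Lemma 4.2.** *Let $n$ and $b$ be as in Proposition 3.4. Let $e\in W_{2n}\cap W_{2b+1}$ be represented by $v\in Q_n$ and by a functional $p$ on $QB^{2b+1}$. Let $T\colon O^r\to O^{n+b}$ be a composite of the operators $S_k$ and $L$. Assume that $To_r\equiv o_{n+b}$ for all $\xi$, and that $(v\otimes p)T\equiv0$ on decomposable elements. Then $e\in W_{2r+1}+V_{n+b}$.*

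*Proof.* Put $j=n+b$, and choose a functional $\tilde c$ on $O^j$ which is $v\otimes p$ on decomposable elements. Take $u$ and $c$ from Proposition 3.4, and regard $c$ as a functional on $B^{2j}$.

Both $pSq^2$ and $u$ represent $e$. Since $b\ne2$, we have $pSq^2\equiv u$ by Theorem 3.5. Also $vSq^2\equiv0$ by Theorem 2.2. Thus $\tilde cSq^2-c$ is even on decomposable elements, and so it represents some $e'\in W_{2j}$.

The class $s_{2j}-\frac12s_j^2$ lies in $B$ and projects to $\bar q_j$. On the cohomology of $BU$, the operation $Sq^2$ is the reduction of the derivation $\sum z_i^2\,\partial/\partial z_i$, which sends $s_m$ to $(m+1)s_{m+1}$. Hence
$$Sq^2\bigl(s_{2j}-\tfrac12s_j^2\bigr)\equiv o_j+(j+1)s_js_{j+1}.$$
For dimensional reasons $\tilde c(s_js_{j+1})=0$. Therefore $\tilde c(o_j)\equiv e(\xi)+e'(\xi)$.

By the assumptions on $T$, the functional $\tilde cT$ now represents $e+e'$ as an element of $W_{2r+1}$. Since $e$ and $e+e'$ lie in $W_3$, we have $e'\in V_j$. ∎

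*Proof of Theorem A.* It remains to show that
$$V_{r+1}\subset W_{2r+1}\qquad\text{for }r\ge1. \tag{4.3}$$
This is clear for $r=1$, and for large $r$.

First we prove (4.3) for odd $r\ge3$, by downward induction. By the inductive hypothesis and (4.2), $V_{r+3}\subset W_{2r+5}\subset W_{2r+1}$. We apply Lemma 4.2 with $b=1$, so that $pd=pL=0$.

- For $n=r+2$ and $T=dL$, we have $(v\otimes p)T=vdL\otimes p\equiv0$ by Proposition 3.1. Thus $V_{r+2}\subset W_{2r+1}+V_{r+3}=W_{2r+1}$.
- For $n=r+1$ and $T=L$, we have $(v\otimes p)T=vL\otimes p\equiv0$. Thus $V_{r+1}\subset W_{2r+1}+V_{r+2}=W_{2r+1}$.

Next we prove (4.3) for even $r$, again by downward induction. Put $k=h(r)$, and let $e\in V_{r+1}$. By the odd case, $e\in V_k\subset W_{2k-1}$. We apply Lemma 4.2 with $n=r+1$, $b=k-1$ and $T=S_k$.

We have $pS_i\equiv0$ for $i>0$ by Lemma 4.1, since $w^{k-1}$ is not in the image of any Steenrod operation of positive degree on $\mathbb HP^\infty$. We have $vS_k\equiv0$ by (3.7) and Proposition 3.3, since $\gamma(r+1,k)\equiv\binom{r+k}k\equiv0$. Thus $(v\otimes p)S_k\equiv0$, and $e\in W_{2r+1}+V_{r+k}$. Finally, by (4.3) for $r+k/2$ and by (4.2),
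$$V_{r+k}\subset V_{r+k/2+1}\subset W_{2r+k+1}\subset W_{2r+1}.$$
This completes the proof of Theorem A. ∎

*Proof of Theorem B.* Since $\pi_1(X)=H_1(X)$ is free, $X$ is equivalent to the product of a torus and its universal cover. The homology of the cover is a subring of that of $X$, and so the cover satisfies (H). Thus we may assume that $X$ is simply connected.

By Theorem A (2), $W_{2j+3}\subset V_{j+1}\subset W_{2j+1}$. So we have two flags in $W_2$:
$$W_2\supset W_4\supset W_6\supset\cdots\qquad\text{and}\qquad W_3\supset W_5\supset W_7\supset\cdots .$$
Any two flags in a finite dimensional vector space have a common adapted basis. Hence $W_2$ has a basis $e_1,\dots,e_g$ such that each $W_m$ is spanned by a subset of it.

Put $I_i=\{m\mid e_i\in W_m\}$. The even members of $I_i$ are $2,4,\dots,2r$ for some $r\ge1$.

- If $3\notin I_i$, then $I_i$ has no odd member, and we put $G_i=Sp(r)$.
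- If $3\in I_i$, then by Theorem A (2) the odd members are $3,5,\dots,2r'+1$ with $r'=r-1$ or $r$. So $I_i=\{2,3,\dots,n\}$ for some $n$, and we put $G_i=SU(n)$.

In both cases the type of $G_i$ is $(2m-1)_{m\in I_i}$.

By Theorem A (1), the number of generators of $H^*(X)$ in degree $2m-1$ is $\dim W_m$ for $m\ne4$. In degree 7 it is $\dim W_4+s$ for some $s\ge0$. Therefore $X$ has the type of $G_1\times\cdots\times G_g\times(S^7)^s$. This completes the proof of Theorem B. ∎

*Proof of Theorem C.* Here $s=0$. Choose $\xi_1,\dots,\xi_g\in\widetilde K(Y)$ dual to $e_1,\dots,e_g$, and let $x_{i,m}\in H^{2m-1}(X;\mathbb Z/2)$ be the class given by $c_m(\xi_i)$. Then the $x_{i,m}$ with $m\in I_i$ form a basis of the primitive classes, and the others are zero. By (4.1),
$$Sq^{2k}x_{i,m}=\tbinom{m-1}kx_{i,m+k},$$
and the odd squares vanish. This is also the description of $H^*(G_1\times\cdots\times G_g;\mathbb Z/2)$, which completes the proof of Theorem C. ∎

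## References

[1] J F Adams, *On the non-existence of elements of Hopf invariant one*, Ann. of Math. 72 (1960) 20–104

[2] J F Adams, *On Chern characters and the structure of the unitary group*, Proc. Cambridge Philos. Soc. 57 (1961) 189–199

[3] J F Adams, *Stable homotopy and generalised homology*, University of Chicago Press (1974)

[4] J F Adams, M F Atiyah, *$K$–theory and the Hopf invariant*, Quart. J. Math. Oxford 17 (1966) 31–38

[5] K K S Andersen, J Grodal, *The classification of 2–compact groups*, J. Amer. Math. Soc. 22 (2009) 387–436

[6] M F Atiyah, *Power operations in $K$–theory*, Quart. J. Math. Oxford 17 (1966) 165–193

[7] W Browder, E Thomas, *On the projective plane of an $H$–space*, Illinois J. Math. 7 (1963) 492–502

[8] S R Bullett, I G Macdonald, *On the Adem relations*, Topology 21 (1982) 329–332

[9] A Hattori, *Integral characteristic numbers for weakly almost complex manifolds*, Topology 5 (1966) 259–280

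[10] Y Hemmi, *On 3–connected finite $H$–spaces*, Hiroshima Math. J. 15 (1985) 55–67

[11] Y Hemmi, *Homotopy associative finite $H$–spaces and the mod 3 reduced power operations*, Publ. Res. Inst. Math. Sci. 23 (1987) 1071–1084

[12] Y Hemmi, Y Kawamoto, *Higher homotopy commutativity and cohomology of finite $H$–spaces*, Geom. Topol. Monogr. 10 (2007) 167–186

[13] J R Hubbuck, *Generalized cohomology operations and $H$–spaces of low rank*, Trans. Amer. Math. Soc. 141 (1969) 335–360

[14] J P Lin, F Williams, *The type of a torsion free finite loop space*, Topology Appl. 42 (1991)

[15] J P Lin, F Williams, *On six-connected finite $H$–spaces*, Pacific J. Math. 156 (1992)

[16] S P Novikov, *The methods of algebraic topology from the viewpoint of cobordism theory*, Izv. Akad. Nauk SSSR Ser. Mat. 31 (1967) 855–951

[17] R E Stong, *Relations among characteristic numbers I*, Topology 4 (1965) 267–281

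[18] E Thomas, *Steenrod squares and $H$–spaces*, Ann. of Math. 77 (1963) 306–317; *II*, Ann. of Math. 81 (1965) 473–495
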